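\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}

\def\R{\mathbb{R}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cT{{\mathcal T}}
\def\phi{\varphi}
\def\eps{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\title[Partial data for time-dependent media]{A Calder\'on type problem with partial data for time-dependent media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study formally symmetric wave operators in $n\geq2$ space dimensions whose metric, magnetic potential and scalar potential are smooth functions of space and time. We prove that the Dirichlet-to-Neumann map on an open part of the boundary determines all coefficients, up to gauge, in each region swept out from that part by timelike, strictly pseudoconvex hypersurfaces. In particular, measurements in an arbitrarily small space-time neighbourhood of a strictly null-convex boundary point determine a Lorentzian metric near that point. A global uniqueness theorem follows. No analyticity is assumed, and the medium need not be known, or at rest, at any time.
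\end{abstract}

\maketitle

\section{Introduction and main results}

On a Lorentzian manifold $(M,g)$ of dimension $1+n$, $n\geq2$, with timelike boundary consider the formally symmetric hyperbolic expression
\begin{equation}\label{expression}
 \cL=\sum_{k,l=0}^n |g|^{-1/2}(\partial_k+iA_k)\,|g|^{1/2}g^{kl}\,(\partial_l+iA_l)+q,
\end{equation}
whose coefficients vary in space and in time. We show that measurements on an open set $\omega\subset\partial M$ determine $g$, $A$ and $q$, up to the natural gauge, in every region that can be reached from $\omega$ through timelike, strictly pseudoconvex hypersurfaces. The measurements are given by the {\em Dirichlet-to-Neumann map}
\begin{equation}\label{DN}
 \Lambda:C_0^\infty(\omega)\to C^\infty(\omega),\qquad
 f\mapsto\partial_\cL u|_\omega:=\bigl(\partial_\nu u+iA(\nu)u\bigr)|_\omega .
\end{equation}
Here $\nu$ is the inward unit normal, and $u$ is the solution of $\cL u=0$, $u|_{\partial M}=f$, which vanishes in the distant past.

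If $-\cL=\partial_t^2+\cL_0$ with a time-independent elliptic expression $\cL_0$, the Laplace transform turns $\Lambda$ into the family of partial Dirichlet-to-Neumann maps of $\cL_0-\lambda$. Behrndt and Rohleder \cite{BR12} deduced from symmetry and unique continuation that this family determines the Dirichlet realization of $\cL_0$ up to unitary equivalence. The underlying question is whether partial data determine the coefficients themselves. For smooth time-independent media the boundary control method gives a positive answer \cite{BK92,KKL01}, and the recent preprint \cite{O26} treats smooth metrics at the single frequency $\lambda=0$.

For time-dependent media the question is known as the Lorentzian Calder\'on problem. Spectral theory is then unavailable, and Tataru's unique continuation theorem \cite{T95}, on which boundary control rests, fails for smooth coefficients \cite{A83}. Eskin \cite{E07,E17} treated coefficients that are analytic in time. For smooth coefficients Stefanov and Yang \cite{SY18} recovered the Taylor series at the boundary, the lens relation, and light ray transforms of $A$ and $q$; for analytic metrics a local uniqueness theorem for the light ray transform is due to Stefanov \cite{S17}. Alexakis, Feizmohammadi and Oksanen \cite{AFO22,AFO21} determined $q$ from data on the whole boundary when $g$ is known and satisfies curvature bounds. Oksanen, Rakesh and Salo proved that the Minkowski metric is determined among its globally hyperbolic, compactly supported perturbations \cite{ORS24}, and they obtained semiglobal uniqueness results for pairs of anisotropic metrics \cite{ORS26}; see also \cite{CJLT26,FO26}. Without a geometric hypothesis uniqueness can fail even for full data \cite{OS26}. To our knowledge, it was not known that local data determine a general smooth metric, or even a potential on a general smooth background, in a neighbourhood of a boundary point.

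We prove such a result. Its geometric hypothesis is modelled on the foliation condition in the Riemannian rigidity theorem of Stefanov, Uhlmann and Vasy \cite{SUV21}. The two media to be compared are as follows.

\begin{assumption}\label{A1}
For $j=1,2$, $(M_j,g_j)$ is a smooth connected Lorentzian manifold of dimension $1+n$, $n\geq2$, and signature $(-,+,\dots,+)$, with timelike boundary. It is time oriented by a smooth proper function $t_j:M_j\to\R$ with timelike differential. The expression $\cL_j$ has the form \eqref{expression} with the metric $g_j$, a smooth real one-form $A_j$ and a smooth real function $q_j$. The boundaries have an open subset $\omega$ in common, on which the induced metrics and time orientations agree.
\end{assumption}

The induced metric and time orientation appear in the principal symbol of $\Lambda$, cf.\ \cite{SY18}; we simply count them as part of the data. The next condition concerns only the first medium.

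\begin{assumption}\label{A2}
$D=\{\rho<0\}$, where $\rho\in C^\infty(M_1)$ is real, $K=\{\rho\leq0\}$ is compact, $K\cap\partial M_1\subset\omega$, and at each point of $K$
\begin{equation}\label{convex}
 \begin{gathered}
 g_1(d\rho,d\rho)>0,\\
 \Hess_{g_1}\rho\,(Y,Y)<0\quad\text{for all null vectors $Y\neq0$ with $Y\rho=0$.}
 \end{gathered}
\end{equation}
\end{assumption}

Thus the level sets of $\rho$ are timelike, and light rays tangent to them bend towards smaller values of $\rho$. This is H\"ormander's condition for unique continuation. It involves only first derivatives of $g_1$.

A {\em gauge transformation} on an open set $V\subset M_1$ is an operator $Tu=\alpha\cdot(u\circ\Phi)$, where $\Phi:V\to M_2$ is smooth with invertible differential and $\alpha$ is a smooth complex function without zeros, such that
\begin{equation}\label{gauge}
 \cL_1T=\beta\,T\cL_2
\end{equation}
for some smooth $\beta>0$. We say that $T$ {\em preserves Cauchy data} if $Tu=u$ and $\partial_{\cL_1}Tu=\partial_{\cL_2}u$ on $V\cap\omega$ for all $u\in C^\infty(M_2)$. In that case $\Phi$ fixes $V\cap\omega$ pointwise.

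\begin{theorem}\label{uniqueness}
Let Assumptions~\ref{A1} and \ref{A2} hold, and suppose that $\Lambda_1f=\Lambda_2f$ on $\omega$ for all $f\in C_0^\infty(\omega)$. Then there is exactly one gauge transformation on $D$ which preserves Cauchy data. The map $\Phi:D\to M_2$ is injective, and
\[
 \Phi^*g_2=\beta g_1,\qquad \Phi^*dA_2=dA_1 .
\]
If $A_j=0$ and $q_j=0$ for $j=1,2$, then $\Phi^*g_2=g_1$.
\end{theorem}

A point $p\in\partial M_1$ is called {\em strictly null-convex} if \eqref{convex} holds at $p$ for a boundary defining function which is positive in the interior. At such a point the data may be confined to an arbitrarily small set in space and time.

\begin{corollary}\label{local}
Let Assumption~\ref{A1} hold, let $p\in\omega$ be strictly null-convex for $g_1$, and let $\Lambda_1=\Lambda_2$. Then the conclusions of Theorem~\ref{uniqueness} hold in a neighbourhood of $p$ in $M_1$.
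\end{corollary}

Our second theorem is global in time and, for full data, also in space.

\begin{theorem}\label{global}
Let $(\Omega,g_\Omega)$ be a compact connected Riemannian manifold with boundary, and let $\psi\in C^\infty(\Omega)$ satisfy $d\psi\neq0$ and $\Hess\psi>0$ on $\{\psi\geq0\}$. There is $\delta>0$ with the following property. Let Assumption~\ref{A1} hold with
\[
 M_1=\R\times\Omega,\qquad \omega\supset\R\times\bigl(\partial\Omega\cap\{\psi>0\}\bigr),
\]
and let $g_1$ be conformal to a metric whose uniform $C^1$-distance from $-dt^2+g_\Omega$ is less than $\delta$. If $\Lambda_1=\Lambda_2$, then the conclusions of Theorem~\ref{uniqueness} hold on $\R\times\{\psi>0\}$. If, moreover, $\psi>0$ on $\Omega$ and $\omega=\partial M_2$, then $\Phi$ is a diffeomorphism from $M_1$ onto $M_2$.
\end{theorem}

For instance, let $\Omega\subset\R^n$ and let $B$ be a closed ball containing the inaccessible part of $\partial\Omega$. Then a medium whose metric is $C^1$-close to the Minkowski metric is determined in $\R\times(\Omega\setminus B)$. The potentials may be large, and the competitor $(M_2,\cL_2)$ is arbitrary. The coefficients are smooth throughout; we make no claim about the Lipschitz class of \cite{BR12}.

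The main step is Proposition~\ref{continuation}. By symmetry, $\Lambda$ also determines the measurements for the backward problem. A light ray almost tangent to a level set of $\rho$ has both ends in the region where the medium is already known. We send a forward wave from one end and a backward wave from the other, supported on opposite sides of the same characteristic hypersurface, in such a way that their singularities cancel. The sum is a smooth solution which vanishes on that hypersurface. Finitely many one-parameter families of such solutions control the coefficients without loss of derivatives, and the inverse problem becomes a unique continuation problem.

Several ingredients are borrowed. The use of Carleman estimates for inverse problems goes back to Bukhgeim and Klibanov \cite{BK81}. Rakesh and Salo \cite{RS20} joined two waves along a characteristic plane in a time-independent problem. Families of delayed waves were used for time-dependent lower order terms in \cite{KRS21}, and the recovery of a metric from finitely many such families and their eikonal functions appears in \cite{ORS24,ORS26}. Lemma~\ref{boundary} is a variant of the boundary determination in \cite{LU89,SY18}. The global argument, with Green's operators and with solutions as coordinates, follows the pattern of \cite{LU01,LLS20}.

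Section~\ref{proofs} contains the proofs. Standard facts on the mixed problem and on conformal maps are collected in an appendix.

\section{Proofs of Theorem~\ref{uniqueness} and Theorem~\ref{global}}\label{proofs}

We first prove a continuation result at interior points, then remove the boundary from the problem, and finally sweep out $D$.

By a {\em wave operator} with metric $g$ we mean an operator
\[
 P=\Box_g+2g(b,d\,\cdot\,)+q,\qquad \Box_g=\textstyle\sum|g|^{-1/2}\partial_k|g|^{1/2}g^{kl}\partial_l,
\]
with a smooth complex one-form $b$ and a smooth complex function $q$. This class contains \eqref{expression}, with $b=iA$. It is stable under transposition, under conjugation by functions without zeros, and under multiplication by positive functions. The last operation changes $g$ conformally, which does not affect \eqref{convex}. We write $G^+F$ and $G^-F$ for the solutions of $Pu=F$ with zero Dirichlet data which vanish in the distant past and in the distant future, respectively.

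Gauge transformations between wave operators are defined as in \eqref{gauge}. A comparison of the terms of order two and one gives
\begin{equation}\label{law}
 \Phi^*g_2=\beta g_1,\qquad
 \frac{d\alpha}{\alpha}=\frac{n-1}{4}\,\frac{d\beta}{\beta}+\Phi^*b_2-b_1 .
\end{equation}

\begin{lemma}\label{rigid}
A gauge transformation on a connected set is determined by the values of $\Phi$, $d\Phi$, $\alpha$ and $d\alpha$ at one point.
\end{lemma}

\begin{proof}
By \eqref{law} these values give $\beta$ and $d\beta$ at that point. They therefore determine the conformal map $\Phi$; see the Appendix. Then \eqref{law} determines $\alpha$.
\end{proof}

We use H\"ormander's uniqueness theorem in the following form.

\begin{proposition}\label{ucp}
Let $P$ be a wave operator with metric $g_1$, and let $\rho$ satisfy \eqref{convex} at an interior point $p$. Let $w$ be a smooth function near $p$ with values in a separable Hilbert space, such that $\|Pw\|\leq C(\|w\|+\|\nabla w\|)$ pointwise and $w=0$ where $\rho<\rho(p)$. Then $w=0$ near $p$.
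\end{proposition}

For scalar $w$ this is \cite[Theorem~28.3.4]{H85}, since \eqref{convex} makes the level set strongly pseudoconvex. The underlying Carleman estimate is an inequality between squared $L^2$-norms. It can be summed over the components of $w$ in an orthonormal basis, so the same proof gives the statement above.

Next we construct progressing waves. A {\em model operator} is a wave operator on $\R^{1+n}$ which has constant coefficients outside a compact set and for which $dx^0$ is timelike. Near an interior point, $G^\pm$ coincide with the solution operators of a model operator; see \eqref{locality}.

Let $P$ be a model operator and $Z=\{|x^0|\leq2\eps\}$. If $\eps$ is small, the method of characteristics extends every nonconstant real affine function on $\{x^0=-\eps\}$ to a smooth solution of
\[
 g(d\phi,d\phi)=0,\qquad g(d\phi,dx^0)<0\qquad\text{in }Z .
\]
We call $\phi$ a {\em phase}. It does not decrease along future directed causal curves. Its {\em rays}, the integral curves of its gradient, are null geodesics which foliate $Z$. For a null covector $\zeta$ at $0$ with $g(\zeta,dx^0)<0$ let $\gamma_\zeta$ be the corresponding null geodesic through $0$, parametrized by $x^0$. Transporting $\zeta$ back to $\gamma_\zeta(-\eps)$ we find a phase with $\phi(0)=0$ and $d\phi(0)=\zeta$.

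Let $\chi\in C_0^\infty(\{|x^0+\eps|<\eps/2\})$, and put $\cT a=2g(d\phi,da)+\bigl((P-q)\phi\bigr)a$. Define $a_1,a_2,\dots$ by integrating
\[
 \cT a_1=\chi,\qquad \cT a_{k+1}=-Pa_k,\qquad a_k|_{x^0=-2\eps}=0,
\]
along the rays. All $a_k$ are supported in the {\em tube} of forward rays from $\supp\chi$. If $\chi\geq0$ is positive at a point $x_-$ and has sufficiently small support, then $a_1\neq0$ on the ray through $x_-$ beyond $\supp\chi$; we always choose $\chi$ in this way. With $\sigma=\phi(x)-s$, $s\in\R$, form the Borel sum
\begin{equation}\label{borel}
 v(x,s)=\sum_{k\geq1}a_k(x)\frac{\sigma^k}{k!}\,\theta(N_k\sigma),
\end{equation}
where $\theta\in C_0^\infty(\R)$ equals $1$ near $0$ and $N_k\to\infty$ sufficiently fast. Put $R=Pv-\chi$, $v^\pm=vH(\pm\sigma)$ and $R^\pm=RH(\pm\sigma)$, where $H$ is the Heaviside function.

\begin{lemma}\label{waves}
The functions $R^\pm$ are smooth on $Z\times\R$, and $Pv^\pm=\chi H(\pm\sigma)+R^\pm$. In particular,
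\begin{equation}\label{forward}
 G^+\bigl(\chi H(\sigma)\bigr)=v^+-G^+R^+\quad\text{in }Z,
\end{equation}
where $G^+R^+$ is smooth in $(x,s)$ and supported in $\{\sigma\geq0\}$.
\end{lemma}

\begin{proof}
The eikonal equation gives $P(a\sigma^k)=k\sigma^{k-1}\cT a+\sigma^kPa$. Hence $R$ vanishes to infinite order on $\{\sigma=0\}$. On this set $v=0$ and $g(d_xv,d\phi)=0$, so no surface terms occur in $Pv^\pm$. The assertion on the support follows from finite speed of propagation and the monotonicity of $\phi$.
\end{proof}

As a first application we show that there are enough solutions to serve as coordinates. An interior point $p$ is called {\em accessible} from an open set $O$ if it is the future endpoint of a null geodesic segment which, except possibly for $p$, lies in $O$.

\begin{lemma}\label{jets}
Let $P$ be a wave operator on a manifold as in Assumption~\ref{A1}, let $O$ be an open subset of its interior, and consider the functions $u=G^+F$, $F\in C_0^\infty(O)$.
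\begin{enumerate}
\item[(i)] If $p$ is accessible from $O$, then $(u(p),du(p))$ takes all complex values, even if $\supp F$ is confined to a given neighbourhood of $p$.
\item[(ii)] If $p\neq p'$ are accessible from $O$, then the functionals $u\mapsto u(p)$ and $u\mapsto u(p')$ are linearly independent.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume that $P$ is a model operator and $p=0$. Suppose that $\mu u(0)+Yu(0)=0$ for all these $u$, with a number $\mu$ and a complex vector $Y$. For small $\eps$ the point $\gamma_\zeta(-\eps)$ lies in $O$, and close to $0$, for an open set of null covectors $\zeta$. For such $\zeta$ take $\chi$ supported near that point and let $u^+$ be the function \eqref{forward}. Integration against a test function in $s$ makes the source smooth. Hence $\mu u^+(0,s)+Yu^+(0,s)=0$ for $s\neq0$. As $s\uparrow0$ we get $a_1(0)\zeta(Y)=0$. Thus $Y=0$, and then $\mu=0$.

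(ii) Both functionals are nonzero by (i). Let $t(p')\leq t(p)$. If $F$ is supported close to $p$, then $u(p')=0$ by \eqref{locality}, while $u(p)\neq0$ is possible by (i).
\end{proof}

The following proposition is the heart of the paper.

\begin{proposition}\label{continuation}
Let $P_1,P_2$ be model operators and $V$ a neighbourhood of $0$. Let $\rho\in C^\infty(V)$ satisfy $\rho(0)=0$ and \eqref{convex} at $0$, and put $V^-=\{\rho<0\}$. Assume that $P_1=P_2$ in $V^-$ and that
\begin{equation}\label{green}
 G_1^\pm F=G_2^\pm F\quad\text{in }V^-,\qquad F\in C_0^\infty(V^-),
\end{equation}
for both signs. Then near $0$ there is a gauge transformation between $P_1$ and $P_2$ which is the identity where $\rho\leq0$.
\end{proposition}

\begin{proof}
By continuity, \eqref{green} holds for all $F\in L^2$ with compact support in $V^-$.

{\bf Step 1.} We choose the rays. Since $\ker d\rho$ is a timelike hyperplane and $n\geq2$, some null geodesic $\gamma_{\zeta_*}$ of $g_1$ is tangent to $\{\rho=0\}$ at $0$. By \eqref{convex} we can fix $\eps$ so small that $\gamma_{\zeta_*}$ stays in $V$ and $(\rho\circ\gamma_{\zeta_*})''<0$ on $[-\eps,\eps]$, and that phases exist for both operators. Consider the null covectors $\zeta$ close to $\zeta_*$ with $(\rho\circ\gamma_\zeta)'(0)>0$. They form a nonempty open subset $\mathcal C$ of the null cone. By concavity and continuity,
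\[
 \gamma_\zeta\bigl([-\eps,0)\bigr)\subset V^-,\qquad \gamma_\zeta(\eps)\in V^-,\qquad\zeta\in\mathcal C .
\]
Fix $\zeta\in\mathcal C$ and put $x_\pm=\gamma_\zeta(\pm\eps)$. Let $\phi_1$ be the phase for $P_1$ with $\phi_1(0)=0$ and $d\phi_1(0)=\zeta$, and let $\phi_2$ be the phase for $P_2$ with the same values on $\{x^0=-\eps\}$. Then $\phi_1=\phi_2$ near $x_-$. The two rays from $x_-$ coincide until they reach $0$, so $\phi_2(0)=0$ and $d\phi_2(0)=\zeta$. We carry out the construction \eqref{borel} for both operators, with the same $\chi$ supported near $x_-$ and the same $\theta$ and $N_k$. Its ingredients are denoted by $\sigma_j$, $a_{k,j}$, $v_j$ and $R_j$.

{\bf Step 2.} We show that the two waves agree where they leave the unknown region. The source $F^+=\chi H(\sigma_j)$ does not depend on $j$. Hence the functions $u_j^+=G_j^+F^+$ agree on $V^-\times\R$. By \eqref{forward}, $s\mapsto u_j^+(x,s)$ is smooth except at $s=\phi_j(x)$, where its $k$-th derivative jumps by $(-1)^{k+1}a_{k,j}(x)$. Since $a_{1,1}(x_+)\neq0$, it follows that $\phi_1=\phi_2$ in a neighbourhood $W\subset V^-$ of $x_+$. We fix $W$. For every choice of $\chi$ we then have $a_{k,1}=a_{k,2}$ in $W$ for all $k$, and so
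\begin{equation}\label{match}
 v_1^-=v_2^-\quad\text{on }W\times\R .
\end{equation}
Moreover, $a_{1,2}(x_+)\neq0$, however small $\supp\chi$ is. Therefore the ray of $\phi_2$ through $x_-$ also passes through $x_+$. We now take $0<\eta<\eps/2$ and $\supp\chi$ so small that both tubes meet the layer $\{|x^0-\eps|\leq\eta\}$ only inside $W$.

{\bf Step 3.} We cancel the singularities by a backward wave. Let $\kappa=\kappa(x^0)$ be smooth, equal to $1$ for $x^0\leq\eps-\eta$ and to $0$ for $x^0\geq\eps+\eta$. By \eqref{match},
\[
 F^-=[P_j,\kappa]\,v_j^-
\]
does not depend on $j$. For each $s$ it is a bounded function with compact support in $W$. Lemma~\ref{waves} yields
\[
 G_j^-F^-=\kappa v_j^--G_j^-(\kappa R_j^-)-G_j^-\bigl(\chi H(-\sigma_j)\bigr),
\]
and the last term vanishes for $x^0>-\eps/2$. For $|x^0|<\eps/2$ we thus have
\[
 u_j:=G_j^+F^++G_j^-F^-=v_j-G_j^+R_j^+-G_j^-(\kappa R_j^-).
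\]
The last two terms are smooth in $(x,s)$. They are supported in $\{\sigma_j\geq0\}$ and $\{\sigma_j\leq0\}$, respectively, and hence vanish to infinite order on $\{\sigma_j=0\}$. From now on write $a_j$ for $a_{1,j}$. We have found smooth functions $u_j(x,s)$, for $x$ near $0$ and $s\in\R$, such that
\begin{equation}\label{family}
 P_ju_j=0,\qquad u_j=a_j\,(\phi_j-s)+O\bigl((\phi_j-s)^2\bigr),\qquad u_1=u_2\ \text{ where }\rho\leq0 .
\end{equation}
Here $a_j(0)\neq0$, $\cT_ja_j=0$ near $0$, $\phi_j(0)=0$ and $d\phi_j(0)=\zeta$.

{\bf Step 4.} We fix the gauge. A quadratic form of rank at least three is irreducible, so a quadratic form vanishing on $\mathcal C$ is a multiple of the dual metric at $0$. Choose $\zeta^0,\dots,\zeta^m\in\mathcal C$ which already have this property, and such that $\zeta^0,\dots,\zeta^n$ form a basis. Let $u_j^l$, $\phi_j^l$ and $a_j^l$ be the functions in \eqref{family} for $\zeta=\zeta^l$. Then $\alpha_j=\partial_su_j^0(\cdot,0)$ is a solution with $\alpha_j(0)\neq0$. With suitable constants $\mu_l$, independent of $j$, the functions
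\[
 z_j^l=\mu_l\,u_j^l(\cdot,0)/\alpha_j,\qquad 0\leq l\leq n,
\]
satisfy $z_j^l(0)=0$ and $dz_j^l(0)=\zeta^l$. Their real parts are two systems of coordinates near $0$ which agree where $\rho\leq0$.

Replace $P_j$ by $\alpha_j^{-1}P_j\alpha_j$, divide $u_j^l$ and $a_j^l$ by $\alpha_j$, and express all objects with index $j$ in the $j$-th system; express $\rho$ in the first. Finally, fix a constant covector $\vartheta$ which is spacelike at $0$, and divide $P_j$ by $g_j(\vartheta,\vartheta)$. These changes agree for $j=1,2$ where $\rho\leq0$. They preserve \eqref{convex}, \eqref{family}, and the eikonal and transport equations. Keeping the notation, we now have
\[
 P_j=\sum_{k,l} g_j^{kl}\partial_k\partial_l+B_j,\qquad g_j(\vartheta,\vartheta)=1,\qquad z_j^l=x^l+iy_j^l,
\]
with complex vector fields $B_j$ and real functions $y_j^l$. It remains to prove that $P_1=P_2$ near $0$.

{\bf Step 5.} Put $h=(g_1^{kl}-g_2^{kl})$ and $B=B_1-B_2$, and consider
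\[
 w(x)=\bigl(u_1^l(x,\cdot)-u_2^l(x,\cdot)\bigr)_{l=0}^m\in H^3(-1,1)^{m+1},\qquad
 e(x)=\|w(x)\|+\|\nabla w(x)\| .
\]
Then $w=0$ where $\rho\leq0$. From $P_1(u_1^l-u_2^l)=(P_2-P_1)u_2^l$ we get $\|P_1w\|\leq C(|h|+|B|)$. We claim that
\begin{equation}\label{key}
 |h(x)|+|B(x)|\leq Ce(x)\quad\text{for $x$ near }0 .
\end{equation}
Granting this, Proposition~\ref{ucp} gives $w=0$ near $0$, and then \eqref{key} gives $P_1=P_2$.

To prove \eqref{key} we omit the index $l$ and use the embedding $H^3(-1,1)\subset C^2[-1,1]$. By \eqref{family},
\[
 |\phi_1-\phi_2|\leq C|u_1(x,\phi_2)|=C|(u_1-u_2)(x,\phi_2)|\leq Ce .
\]
Consequently $(\partial u_1)(x,\phi_1)-(\partial u_2)(x,\phi_2)=O(e)$ for each derivative $\partial$ of order at most one in $x$ and at most two in $s$. At $s=\phi_j(x)$ we have
\[
 a_j=-\partial_su_j,\qquad d\phi_j=a_j^{-1}d_xu_j,\qquad da_j=-d_x\partial_su_j-(\partial_s^2u_j)\,d\phi_j .
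\]
Hence $a_1-a_2$, $d\phi_1-d\phi_2$ and $da_1-da_2$ are $O(e)$. The two eikonal equations give
\[
 h(d\phi_1,d\phi_1)=g_2(d\phi_2,d\phi_2)-g_2(d\phi_1,d\phi_1)=O(e)
\]
for every $l$. As $h(\vartheta,\vartheta)=0$, the choice of the $\zeta^l$ implies $h=O(e)$ near $0$.

Next, the transport equation reads
\[
 2g_j(d\phi_j,da_j)/a_j+\sum_{k,k'} g_j^{kk'}\partial_k\partial_{k'}\phi_j+B_j\phi_j=0 .
\]
Its middle term is real. Taking imaginary parts and subtracting, we find $(\Imag B)\phi_1^l=O(e)$ for every $l$, so that $\Imag B=O(e)$. Finally, the real part of the equation $P_jz_j^l=0$ is
\[
 (\Real B_j)x^l=(\Imag B_j)y_j^l,
\]
and $dy_1^l-dy_2^l=O(e)$ because $z_1^l-z_2^l=\mu_l(u_1^l-u_2^l)(\cdot,0)$. Thus $\Real B=O(e)$, and \eqref{key} is proved.
\end{proof}

The last preparation converts the boundary data into the interior data \eqref{green}.

\begin{lemma}\label{boundary}
Under the hypotheses of Theorem~\ref{uniqueness} there are extensions $\widetilde M_j=M_j\cup\overline E$, obtained by attaching the same open set $E$ along an open set $\omega_0$ with $K\cap\partial M_1\subset\omega_0\Subset\omega$, and wave operators $P_j$ on $\widetilde M_j$ with the following properties.
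\begin{enumerate}
\item[(i)] $\widetilde M_j$ has smooth timelike boundary, and $t_j$ extends to a proper function with timelike differential. On $E$ the operators and the time orientations agree.
\item[(ii)] On $M_j$ we have $P_j=(\beta_j\alpha_j)^{-1}\cL_j\alpha_j$ with smooth $\alpha_j\neq0$ and $\beta_j>0$. On $\omega_0$ we have $\alpha_j=\beta_j=1$ and $\partial_{\cL_j}\alpha_j=0$, and the normals $\nu_1,\nu_2$ are identified.
\item[(iii)] $G_1^\pm F=G_2^\pm F$ in $E$ for all $F\in C_0^\infty(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf Step 1.} We normalize the operators. As $\omega$ is noncharacteristic, Cauchy problems on $\omega$ have unique solutions in Taylor series, which Borel's lemma realizes by smooth maps. In this step equations are understood to infinite order at $\omega$.

Let $\alpha_j$ solve $\cL_j\alpha_j=0$ with $\alpha_j=1$ and $\partial_{\cL_j}\alpha_j=0$ on $\omega$. Then $\alpha_j^{-1}\cL_j\alpha_j$ is the sum of a real operator $Q_j$ with $Q_j1=0$ and an imaginary vector field. Fix a torsion-free connection $\nabla$ on $\omega\times\R$, with Christoffel symbols $\Gamma^r_{kl}$, and denote the last coordinate by $z=x^n$. Let $\Psi_j$ be a map from a neighbourhood of $\omega$ in $M_j$ to $\omega\times\R$ which solves the coordinate independent system
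\[
 Q_j\Psi_j^r+\sum_{k,l}\Gamma^r_{kl}(\Psi_j)\,g_j(d\Psi_j^k,d\Psi_j^l)=0
\]
with $\Psi_j(x')=(x',0)$ and $d\Psi_j(\nu_j)=\partial_z$ on $\omega$. We use $\Psi_j$ as collar coordinates and put $\beta_j=g_j(dz,dz)$. Then $P_j=(\beta_j\alpha_j)^{-1}\cL_j\alpha_j$ takes the form
\[
 P_j=\sum_{k,l}\widetilde g_j^{kl}\nabla_k\nabla_l+iB_j,\qquad \widetilde g_j^{nn}=1,\quad B_j\text{ a real vector field}.
\]
Shrink $\omega$ to a relatively compact neighbourhood of $K\cap\partial M_1$, and extend $\alpha_j$ and $\beta_j$ to $M_j$ by cutting off their logarithms. Then $\Lambda_j$ is the map $u|_\omega\mapsto\partial_zu|_\omega$ for the equation $P_ju=0$.

{\bf Step 2.} We show that $h=(\widetilde g_1^{kl}-\widetilde g_2^{kl})$ and $B=B_1-B_2$ vanish to infinite order on $\omega$. By Assumption~\ref{A1}, $h=0$ on $\omega$. Suppose inductively that $h=z^m\widehat h$ and $B=z^{m-1}\widehat B$ with $m\geq1$ and smooth $\widehat h,\widehat B$.

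In a chart of $\omega$ take a constant covector $\xi$ with $\mu^2:=\widetilde g_1(\xi,\xi)>0$, $\mu>0$, near a given point, and a real test function $\chi$ supported there. We solve the eikonal and transport equations in Taylor series at $z=0$, with phase $x'\cdot\xi+i\mu z+O(z^2)$, and cut off in $z$. This gives compactly supported functions $u_j$ with boundary value $f=e^{i\lambda x'\cdot\xi}\chi$ such that $P_ju_j=O(\lambda^{-\infty})$ with all derivatives, as $\lambda\to\infty$. Likewise there is $v$ with phase $-x'\cdot\xi+i\mu z+O(z^2)$, boundary value $\overline f$ and $P_2^tv=O(\lambda^{-\infty})$.

Since the mixed problem is well posed, $\partial_zu_j|_\omega=\Lambda_jf+O(\lambda^{-\infty})$. Thus $u_1-u_2$ has Cauchy data $O(\lambda^{-\infty})$, and Green's formula gives
\[
 \int v\,(P_1-P_2)u_1\,dx=O(\lambda^{-\infty}).
\]
Put $\zeta=(\xi,i\mu)$ and substitute $z=y/\lambda$. The integral becomes
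\[
 -\lambda^{1-m}\int\!\!\int_0^\infty\chi^2\bigl(y^m\,\widehat h(\zeta,\zeta)+y^{m-1}\zeta(\widehat B)\bigr)e^{-2\mu y}\,dy\,dx'+O(\lambda^{-m}),
\]
with $\widehat h$ and $\widehat B$ taken at $z=0$. As $\chi$ is arbitrary,
\[
 m\,\widehat h(\zeta,\zeta)-2i\,\zeta_n\,\zeta(\widehat B)=0 .
\]
At each point of $\omega$ these $\zeta$ are Zariski dense in the irreducible complex null cone. So the left hand side, as a quadratic form in $\zeta$, is a multiple of $\widetilde g_1(\zeta,\zeta)$, and the same holds for its real and imaginary parts. Now $\widehat h^{nn}=0$, and $\zeta_n\zeta(\widehat B)$ has rank at most two. Hence $\widehat h=0$ and $\widehat B=0$ on $\omega$, which completes the induction.

{\bf Step 3.} By Step 2, a smooth extension of $P_1$ to $z<0$ also extends $P_2$ smoothly. Choose $0\leq\kappa\in C_0^\infty(\omega)$ positive on $K\cap\partial M_1$, and put $\omega_0=\{\kappa>0\}$ and $E=\{-\eps\kappa(x')<z<0\}$. For small $\eps$ we have (i) and (ii).

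Let $\Lambda_j^-$ be defined as in \eqref{DN} with solutions vanishing in the distant future. Green's identity for the symmetric expression $\cL_j$ shows
\begin{equation}\label{adjoint}
 (\Lambda_jf,f')_{L^2(\omega)}=(f,\Lambda_j^-f')_{L^2(\omega)},\qquad f,f'\in C_0^\infty(\omega).
\end{equation}
Hence $\Lambda_1^-=\Lambda_2^-$. Now let $u=G_1^\pm F$ with $F\in C_0^\infty(E)$. The trace of $u$ on $\partial M_1$ is supported in $\supp\kappa$. The forward, respectively backward, solution of $P_2u'=0$ in $M_2$ with this trace has the same Cauchy data on $\omega$ as $u$, and so the same Taylor series. Therefore $u|_{\overline E}$ and $u'$ form a smooth function on $\widetilde M_2$. By uniqueness it equals $G_2^\pm F$, which proves (iii).
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{uniqueness}}]
We work with the operators $P_j$ of Lemma~\ref{boundary}; until the last step $g_j$ denotes the metric of $P_j$. Let $X_j$ be the interior of $\widetilde M_j$, and extend $\rho$ smoothly to $X_1$. For $c\leq0$ the set
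\[
 O_c=E\cup\{x\in M_1:\rho(x)<c\}
\]
is open in $X_1$. On each component of $\{x\in M_1:\rho<c\}$ the function $\rho$ attains its minimum, and it does so on $\omega_0$ because $d\rho\neq0$. Hence each component of $O_c$ meets $E$.

Call $c$ {\em good} if there is a gauge transformation $T$ between $P_1$ and $P_2$ on $O_c$ which is the identity on $E$ and for which $\Phi:O_c\to X_2$ is injective. Such a $T$ is unique by Lemma~\ref{rigid}, and $\Phi$ preserves the time orientation. Every $c\leq\min_K\rho$ is good, and by uniqueness the supremum of the good numbers is good. In Steps 2--5 we show that a good number $c<0$ is not the largest one.

{\bf Step 1.} We claim that for good $c$
\begin{equation}\label{transfer}
 G_1^\pm(\beta TF)=TG_2^\pm F\quad\text{in }O_c,\qquad F\in C_0^\infty(\Phi(O_c)).
\end{equation}
Note first that a smooth solution of $P_1w=0$ or $P_1^tw=0$ in $O_c$ which vanishes in $E$ is zero. Otherwise $\rho$ would attain a minimum on $\supp w$, contrary to Proposition~\ref{ucp}.

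The operator $R=G_1^\pm-TG_2^\pm T^{-1}\beta^{-1}$ and its transpose map $C_0^\infty(O_c)$ into $C^\infty(O_c)$, and $P_1R=RP_1=0$. If $F\in C_0^\infty(E)$, then $RF$ vanishes in $E$ by Lemma~\ref{boundary}~(iii), so $RF=0$. Hence, for each $F'\in C_0^\infty(O_c)$, the solution $R^tF'$ of the transposed equation vanishes in $E$. Thus $R^tF'=0$, and \eqref{transfer} follows.

Let $\cN$ be the space of pairs $(u_1,u_2)=(G_1^+(\beta TF),G_2^+F)$, $F\in C_0^\infty(\Phi(O_c))$. The function $u_j$ is smooth on $\widetilde M_j$, and $u_1=Tu_2$ in $O_c$.

{\bf Step 2.} Let $c<0$ be good and let $p$ belong to the compact set $S=\{x\in M_1:\rho(x)=c\}$. We find the point of $X_2$ corresponding to $p$. For a small neighbourhood $V$ of $p$ in $X_1$ the set $V^-=V\cap\{\rho<c\}$ lies in $O_c$. Let $\gamma$ be a future directed null geodesic tangent to $\{\rho=c\}$ at $p=\gamma(0)$. Then $\gamma([-\eps,0))\subset V^-$ for small $\eps$, so $p$ is accessible from $O_c$.

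Choose near $p$ a future directed timelike vector field along which $\rho$ strictly decreases. In a fixed short time its flow moves $\gamma([-\eps,0])$ to a compact subset of $V^-$, and $t_2\circ\Phi$ increases along the flow lines. So the increasing function $t_2\circ\Phi\circ\gamma$ is bounded. The reparametrized null geodesic $\Phi\circ\gamma$ therefore extends to an endpoint $p_2\in\widetilde M_2$, and $\beta$ is bounded along $\gamma$; see the Appendix. Integrating \eqref{law} along $\gamma$ we see that $\alpha$ is bounded as well.

If $p_2$ were on $\partial\widetilde M_2$, then $u_2(p_2)=0$, and hence $u_1(p)=0$, for all pairs in $\cN$. This contradicts Lemma~\ref{jets}~(i). Thus $p_2\in X_2$, and $p_2$ is accessible from $\Phi(O_c)$.

{\bf Step 3.} We extend $T$ smoothly across $p$. For pairs $(u_1^l,u_2^l)\in\cN$, $0\leq l\leq n+1$, put
\[
 \Psi_j=\bigl(\Real(u_j^l/u_j^0)\bigr)_{l=1}^{n+1}.
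\]
The requirement that $u_1^0(p)\neq0$ and that $d\Psi_1(p)$ be invertible is the nonvanishing of a real polynomial on $\cN^{n+2}$. By Lemma~\ref{jets}~(i) this polynomial is not identically zero. The same applies to $\Psi_2$ at $p_2$, so we can satisfy both requirements at once.

Taking limits along $\gamma$ we get $\Psi_1(p)=\Psi_2(p_2)$. After shrinking $V$, the map $\widehat\Phi=\Psi_2^{-1}\circ\Psi_1$ is a diffeomorphism from $V$ onto a neighbourhood $V_2$ of $p_2$, and $V^-$ is connected. For $x\in V^-$ the equality $\Phi(x)=\widehat\Phi(x)$ holds if and only if $\Phi(x)\in V_2$. It therefore holds on a nonempty, open and closed subset of $V^-$, that is, on all of $V^-$. The function $\widehat\alpha=u_1^0/(u_2^0\circ\widehat\Phi)$ extends $\alpha|_{V^-}$, and $\widehat\beta=(n+1)^{-1}\operatorname{tr}_{g_1}\widehat\Phi^*g_2$ extends $\beta|_{V^-}$ and is positive near $p$. Put $\widehat Tu=\widehat\alpha\cdot(u\circ\widehat\Phi)$.

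Extend $\Phi$ to $S$ by $p\mapsto p_2$ and to $\omega_0$ by the identity. In either case, and also for $x\in O_c$, the functionals $u_1(x)$ and $u_2(\Phi(x))$ on $\cN$ are nonzero multiples of each other. Moreover, $x$ is accessible from $O_c$ and $\Phi(x)$ from $\Phi(O_c)$; on $\omega_0$ use a transversal ray coming from $E$. Lemma~\ref{jets}~(ii) for $P_2$ shows that the two definitions agree on $S\cap\omega_0$. The same lemma for $P_1$ shows that
\begin{equation}\label{injective}
 \Phi\text{ is injective on }O_c\cup S\cup\omega_0 .
\end{equation}
Since $u_1^l=u_2^l$ in $E$, it follows that $\widehat T$ is the identity on $V\cap E$ if $V$ is small. Thus $\widehat T=T$ on $V\cap O_c$.

{\bf Step 4.} We show that $\widehat T$ is a gauge transformation near $p$. The wave operators $P_1$ and $\widehat\beta\,\widehat TP_2\widehat T^{-1}$ agree in $V^-$. By \eqref{transfer} and \eqref{locality}, the corresponding model operators satisfy \eqref{green} on a smaller neighbourhood. Proposition~\ref{continuation}, composed with $\widehat T$, yields a gauge transformation $T_p$ between $P_1$ and $P_2$ near $p$ which equals $\widehat T$ where $\rho\leq c$.

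We have $p\notin O_c$, and $p_2\notin\Phi(O_c)$ by \eqref{injective}. Hence $u_1^l-T_pu_2^l$ solves the homogeneous equation near $p$. It vanishes where $\rho<c$, and so near $p$, by Proposition~\ref{ucp}. In view of the definition of $\widehat\Phi$ and $\widehat\alpha$, this means $T_p=\widehat T$ near $p$.

{\bf Step 5.} We patch the transformations $T_p$. Fix a vector field $Y$ near $S$ with $Y\rho=1$. Restrict each $T_p$ to a set swept out by the flow of $Y$, for small positive and negative times, from a neighbourhood of $p$ in $\{\rho=c\}$. Each component of the intersection of two such sets meets $\{\rho<c\}$. By Lemma~\ref{rigid}, $T$ and the $T_p$ therefore define one gauge transformation. By compactness its domain contains $O_{c'}$ for some $c'\in(c,0)$.

If $c'$ is close to $c$, then $\Phi$ is injective on $O_{c'}$. Otherwise there are points $x_k\neq x_k'$ with $\Phi(x_k)=\Phi(x_k')$ such that
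\[
 x_k\to x\in S,\qquad x_k'\to x'\in\overline E\cup O_c\cup S .
\]
Extending $\Phi$ to $\overline E$ by the identity, we get $\Phi(x')=\Phi(x)\in X_2$. So $x'\notin\partial\widetilde M_1$, and $x'=x$ by \eqref{injective}. This contradicts the injectivity of $\Phi$ near $x$. Hence $c'$ is good, and we conclude that $0$ is good.

{\bf Step 6.} Let $T$ be the transformation for $c=0$. As $\Phi$ is injective and fixes $E$, it maps $D$ into $M_2$. By Lemma~\ref{boundary}~(ii), $\alpha_1T\alpha_2^{-1}$ is a gauge transformation between $\cL_1$ and $\cL_2$ on $D$ which preserves Cauchy data. This property prescribes $\Phi$, $d\Phi$, $\alpha$ and $d\alpha$ on $D\cap\omega$, so uniqueness follows from Lemma~\ref{rigid}. The formulas for $\Phi^*g_2$ and $\Phi^*dA_2$ follow from \eqref{law}, now applied to $\cL_1$ and $\cL_2$.

Finally, let $A_j=0$ and $q_j=0$. Applying \eqref{gauge} to the constant $1$ we see that $\alpha-1$ solves $\cL_1(\alpha-1)=0$ in $D$, with zero Cauchy data on $D\cap\omega$. The function $(\alpha-1)/\alpha_1$, extended by zero to $E$, is a smooth solution of $P_1w=0$ in $O_0$. By Step 1 it vanishes. Then $d\beta=0$ by \eqref{law}, and $\beta=1$ because the metrics induced on $\omega$ agree.
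\end{proof}

The remaining statements follow by choosing $\rho$ suitably.

\begin{proof}[Proof of Corollary~\ref{local}]
Let $(x',z)$ be coordinates centred at $p$, where $z$ is the boundary defining function. For small $\eps>0$ the function $z+\eps|x'|^2$ satisfies \eqref{convex} at $p$, and hence near $p$. For sufficiently small $\eta>0$ the function $\rho=z+\eps|x'|^2-\eta$, continued with positive values away from $p$, satisfies Assumption~\ref{A2}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{global}}]
Let $g$ be the metric conformal to $g_1$ in the hypothesis, and put $\rho_\eps=\eps^2t^2+\eps-\psi$. The set $\{\rho_\eps\leq0\}$ is compact and meets the boundary only in $\omega$. On this set we have, uniformly,
\[
 d\rho_\eps=-d\psi+O(\eps),\qquad \Hess_g\rho_\eps=-\Hess_{g_\Omega}\psi+O(\eps^2+\delta).
\]
For small $\delta$ the length of a $g$-null vector with respect to $dt^2+g_\Omega$ is comparable to that of its spatial part. Hence \eqref{convex} holds if $\delta$ and $\eps$ are small, in terms of $(\Omega,g_\Omega,\psi)$ only. As $\eps\downarrow0$, the sets $\{\rho_\eps<0\}$ increase to $\R\times\{\psi>0\}$. The transformations given by Theorem~\ref{uniqueness} are compatible because they are unique. This proves the first assertion.

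Now let $\psi>0$ on $\Omega$ and $\omega=\partial M_1=\partial M_2$. Then $\Phi:M_1\to M_2$ is injective and open, and it fixes the boundary. Fix $y\in\partial\Omega$. For small $\delta$ there is $C$ such that each point $(t,x)$ lies on a piecewise smooth timelike curve from $(t-C,y)$ to $(t+C,y)$. Thus $t_2(\Phi(t,x))$ lies between $t_2(t-C,y)$ and $t_2(t+C,y)$. On the closed timelike line $\R\times\{y\}\subset\partial M_2$ the function $t_2$ is monotone and proper. So $\Phi$ is proper and has closed range. Since $M_2$ is connected, $\Phi$ is onto.
\end{proof}

\begin{remark}
As in \cite{BR12}, the two decisive properties of $\cL$ are unique continuation and formal symmetry. Symmetry enters only through \eqref{adjoint}, the time-domain form of the relation between the Dirichlet-to-Neumann maps at $\lambda$ and $\overline\lambda$. It supplies the backward wave in Step 3 of the proof of Proposition~\ref{continuation}.
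\end{remark}

\section*{Appendix}

We record the standard facts used above.

\subsection*{The mixed problem}
Let $P$ be a wave operator on a manifold $M$ with timelike boundary and a proper function $t$ with timelike differential. If $F\in H^k_{\rm loc}(M)$ and $f\in H^{k+1}_{\rm loc}(\partial M)$, $k\geq0$, vanish for $t<t_0$, then $Pu=F$, $u|_{\partial M}=f$, has a unique solution $u\in H^{k+1}_{\rm loc}(M)$ which vanishes for $t<t_0$. It depends continuously on $F$ and $f$; see \cite[Theorem~24.1.1]{H85}. The same holds with time reversed. By Green's formula, the transpose of $G^\pm$ is the operator $G^\mp$ belonging to $P^t$.

Near an interior point $p$ choose coordinates in which $dx^0$ is timelike and $x^0$ increases to the future. Freezing the coefficients outside a small ball gives a model operator $P_0$ which equals $P$ near $p$. Let $G_0^\pm$ be its solution operators, and let $\theta$ be a test function with small support which equals $1$ near $p$. By finite speed of propagation there is $\eta>0$ such that $[P,\theta]G_0^\pm F$ is supported in $\{\pm(t-t(p))\geq\eta\}$ whenever $F$ is supported sufficiently close to $p$. For such $F$ uniqueness gives
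\begin{equation}\label{locality}
 G^\pm F=\theta\,G_0^\pm F\quad\text{on }\{\pm(t-t(p))<\eta\}. \tag{A.1}
\end{equation}

\subsection*{Conformal maps and null geodesics}
Let $\Phi^*g_2=\beta g_1$ in dimension $1+n\geq3$. The transformation laws of the Levi-Civita connection and of the Schouten tensor express the second derivatives of $\Phi$ and $\beta$ in terms of $(\Phi,d\Phi,\beta,d\beta)$. These quantities thus satisfy an ordinary differential equation along each curve, and on a connected set they are determined by their values at one point.

Along an affinely parametrized, future directed null geodesic in a compact set one has $|\dot\gamma|\leq C\dot t$ and $|\ddot t|=|\Hess t(\dot\gamma,\dot\gamma)|\leq C\dot t^{\,2}$, so $\log\dot t$ is a Lipschitz function of $t$. Hence a null geodesic on which the proper function $t$ is bounded has finite affine length and extends smoothly to its endpoints.

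If $\gamma$ is a null geodesic of $g_1$ with affine parameter $r$, then $\Phi\circ\gamma$ is a null geodesic of $g_2$ with affine parameter $\int\beta\,dr$. For null vectors $Y$,
\[
 (\Phi^*\Ric_2)(Y,Y)=\Ric_1(Y,Y)+(n-1)\,\beta^{1/2}\Hess_{g_1}(\beta^{-1/2})(Y,Y).
\]
It follows by differentiation that, if $y$ solves $(n-1)\ddot y+\Ric_1(\dot\gamma,\dot\gamma)y=0$, then $\beta^{1/2}y$ solves the corresponding linear equation along $\Phi\circ\gamma$. If both geodesics extend to their future endpoints, we can take $y=1$ at the endpoint of $\gamma$, and we conclude that $\beta$ is bounded near that end.

\end{document}
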